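# An Ellipsoid Is Determined by Its Intrinsic Volumes

Claude

*Autonomous unpublished manuscript*

**Abstract.** We prove the conjecture of Gusakova and Zaporozhets that two ellipsoids in $\mathbb R^n$ with the same intrinsic volumes are congruent. To our knowledge it was known only for $n\le3$. The $k$th intrinsic volume of an ellipsoid is proportional to the mean square-root determinant of a rank-$k$ random sketch, and sketching acts asymptotically like ridge regularization. We use a form of this principle that is exact in every dimension, with a random regularization level, to derive a discrete maximum principle. This gives uniqueness together with a global stability estimate whose constant is linear in $n$ and independent of the eccentricity. Uniqueness also holds for Hilbert–Schmidt ellipsoids in Hilbert space.

## 1. Introduction

The intrinsic volumes $V_1(K),\dots,V_n(K)$ of a convex body $K\subset\mathbb R^n$ are its basic measures of size. Up to normalization they include the mean width, the surface area and the volume. They are defined by Steiner's formula
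$$
\operatorname{vol}(K+rB^n)=\sum_{k=0}^n\kappa_{n-k}V_k(K)\,r^{n-k},\tag{1.1}
$$
where $\kappa_j$ is the volume of the unit ball $B^j$ and $V_0=1$. An ellipsoid has $n$ semiaxes, and Gusakova and Zaporozhets conjectured that its $n$ intrinsic volumes determine them (see [10, 12]). The difficulty is that most of these volumes are hyperelliptic integrals in the semiaxes.

We approach the conjecture through random sketching. For $\mathcal E=\mathbf A^{1/2}B^n$, the number $V_k(\mathcal E)$ is a constant multiple of $\mathbb E\det(\mathbf S^\top\mathbf A\mathbf S)^{1/2}$, where $\mathbf S$ is an $n\times k$ Gaussian matrix. LeJeune, Patil, Javadi, Baraniuk and Tibshirani [8] showed that, when $k$ and $n$ grow proportionally,
$$
\mathbf S(\mathbf S^\top\mathbf A\mathbf S)^{-1}\mathbf S^\top\simeq(\mathbf A+\mu\mathbf I)^{-1},\qquad\text{where}\quad \operatorname{tr}[\mathbf A(\mathbf A+\mu\mathbf I)^{-1}]=k.\tag{1.2}
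$$
By Jacobi's formula, the two sides of this equivalence are the gradients in $\mathbf A$ of $\log\det(\mathbf S^\top\mathbf A\mathbf S)$ and of $\min_\mu\log[\mu^k\det(\mathbf I+\mathbf A/\mu)]$. This suggests that the intrinsic volumes probe the single function $\det(\mathbf I+\mathbf A/\mu)$ at $n$ levels of regularization, and should therefore determine it. We prove that they do.

**Theorem 1.1 (Theorems 4.2 and 4.3, informal).** *An ellipsoid of any dimension, finite or infinite, is determined up to congruence by its intrinsic volumes. In dimension $n$, a logarithmic error $\varepsilon$ in these volumes causes a logarithmic error of at most $8n\varepsilon$ in each coefficient of the characteristic polynomial of $\mathbf A$.*

The proof compares the characteristic polynomials of two ellipsoids. We multiply one by a constant so that its coefficients lie below those of the other and touch them at some index $k$. We show that the ratio of the intrinsic volumes is then strictly concave at $k$, unless the polynomials coincide. A constant ratio therefore forces them to coincide.

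### Summary of contributions

1. **Exact ridge equivalence.** We write $V_k$ as the mean of a ridge determinant at a random solution of the fixed-point equation in (1.2). The deterministic solution gives $V_k$ within a factor of 2, for all $\mathbf A$, $k$ and $n$.
2. **Touching principle.** We prove a three-term inequality for two ellipsoids whose characteristic polynomials touch.
3. **Uniqueness and stability.** We settle the conjecture for all $n$, with a global bi-Lipschitz estimate for the coefficients and the optimal Hölder exponent for the semiaxes.
4. **Infinite dimension.** We extend uniqueness to Hilbert–Schmidt ellipsoids.

### Related work

Petrov and Tarasov [12] proved the conjecture in $\mathbb R^3$. Myroshnychenko, Tatarko and Yaskin [10] proved its analogue for *dual* volumes in every dimension by reducing it to a moment problem, and obtained a second proof in $\mathbb R^3$. In that dimension, $V_1$ and $V_2$ can be expressed through dual volumes. Our argument also handles the intermediate volumes $V_2,\dots,V_{n-2}$ that appear when $n\ge4$.

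Kabluchko and Zaporozhets related intrinsic volumes of ellipsoids to Gaussian determinants [6] and studied them in Hilbert space [7]. Gusakova, Spodarev and Zaporozhets [3] expressed every $V_k$ by one-dimensional integrals. The first identity of Theorem 3.1 is their formula in probabilistic form, and we reprove it only for completeness.

Asymptotic ridge formulas for random projections appear in [2] and, in greater generality, in [8]. An exact one for determinantal sampling appears in [9]. From [8] we take the idea of replacing a sketch by a ridge parameter, and that of treating this replacement through determinants. We do not invoke its limit theorems, since uniqueness in a fixed dimension allows no error term.

The order statistics used below are those of Rosén's Pareto sampling [13]. Monotonicity of spectral functions in the elementary symmetric polynomials was studied for entropy and subentropy by Jozsa and Mitchison [5].

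### Organization

Section 2 recalls classical facts, and Section 3 gives the exact equivalence. Section 4 contains the main theorems. Sections 5 and 6 treat their consequences, and Section 7 lists open questions. Each proof that is only sketched in the text is given in full in the supplement.

### Notation

An ellipsoid $\mathcal E$ of dimension $n$ has semiaxes $a_1\ge a_2\ge\dots>0$. We set $b_i=a_i^2$, $\mathbf A=\operatorname{diag}(b_i)$, and
$$
P(s)=\det(\mathbf I+s\mathbf A)=\sum_{j=0}^ne_js^j,\qquad w_k=\frac{2V_k(\mathcal E)}{\kappa_k}.
$$
Thus $e_j$ is the $j$th elementary symmetric function of the $b_i$, with $e_j=0$ for $j<0$ or $j>n$. We write $e_j^{(i)}$ when $b_i$ is omitted. A tilde marks the quantities belonging to a second ellipsoid $\tilde{\mathcal E}$. The variable $s$ plays the role of $1/\mu$.

## 2. Preliminaries

Intrinsic volumes do not depend on the ambient space, so we regard each ellipsoid as full-dimensional in its span. We allow $n=\infty$ when $\sum_ib_i<\infty$. In that case $V_k(\mathcal E)$ is the increasing limit of $V_k$ over the ellipsoids formed from the first $N$ axes, as in [7]. Indices such as $k$ are always finite. Since $V_k>0$ exactly when $k\le n$, the intrinsic volumes determine $n$.

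We use two known formulas, from [14, Chapters 4 and 5] and [6] respectively.

**Lemma 2.1 (Formulas for intrinsic volumes).** *Let $1\le k\le n<\infty$, and let $h(\mathbf u)=(\mathbf u^\top\mathbf A\mathbf u)^{1/2}$ be the support function of $\mathcal E$. Then*
$$
V_k(\mathcal E)=\frac1{k\,\kappa_{n-k}}\int_{S^{n-1}}h\;\sigma_{k-1}(\nabla^2h)\,d\mathbf u,\tag{2.1}
$$
$$
V_k(\mathcal E)=\frac{(2\pi)^{k/2}}{k!}\,\mathbb E\det(\mathbf S^\top\mathbf A\mathbf S)^{1/2}.\tag{2.2}
$$
*Here $d\mathbf u$ is surface measure, $\sigma_j$ is the $j$th elementary symmetric function of the eigenvalues, and $\mathbf S\in\mathbb R^{n\times k}$ has independent standard normal entries.*

Newton's inequalities [4] state that $je_j/((n-j+1)e_{j-1})$ is nonincreasing for $1\le j\le n$. Hence $(e_j)$ is log-concave, and for $1\le l\le k\le j\le n$ with $k<n$,
$$
\frac{e_k}{e_{k-1}}\le\frac lk\cdot\frac{e_l}{e_{l-1}},\qquad
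\frac{e_{j+1}}{e_j}\le\Big(1-\frac{j-k}{n-k}\Big)\frac{e_{k+1}}{e_k}.\tag{2.3}
$$
By taking limits, these facts also hold for $n=\infty$, with $1/(n-k)$ read as $0$.

## 3. Exact ridge equivalence

We randomize the fixed-point equation in (1.2). Let $\xi_i$ be independent with $\mathbb P(\xi_i\ge x)=1/(1+x)$ for $x\ge0$, and set
$$
N(\mu)=\#\{i:b_i\xi_i\ge\mu\},\qquad\text{so that}\qquad \mathbb EN(\mu)=\operatorname{tr}[\mathbf A(\mathbf A+\mu\mathbf I)^{-1}].
$$
Let $M_k$ be the $k$th largest of the numbers $b_i\xi_i$. For $1\le k<n$, the solutions of $N(\mu)=k$ form the interval $(M_{k+1},M_k]$. Either endpoint makes the ridge equivalence exact.

**Theorem 3.1 (Ridge equivalence for intrinsic volumes).** *Let $\Phi_k(\mu)=[\mu^k\det(\mathbf I+\mathbf A/\mu)]^{1/2}$. Then*
$$
w_k=\mathbb E\,\Phi_k(M_k)\quad(1\le k\le n),\qquad w_k=\mathbb E\,\Phi_k(M_{k+1})\quad(0\le k<n).\tag{3.1}
$$
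*If $1\le k<n$ and $\mu_k>0$ solves $\operatorname{tr}[\mathbf A(\mathbf A+\mu_k\mathbf I)^{-1}]=k$, then*
$$
\Phi_k(\mu_k)\le w_k\le2\,\Phi_k(\mu_k).\tag{3.2}
$$
*Moreover, for every $k$,*
$$
e_k\le w_k^2\le4(k+1)e_k.\tag{3.3}
$$

*Proof sketch.* Up to a scalar, $\nabla^2h$ is the residual of $\mathbf A$ after a one-column sketch. This turns (2.1) into an integral of ridge resolvents, which contains the density of $1/M_k$. The two expectations in (3.1) differ by the integral of a total derivative. See Sections SM1 and SM2. ∎

Having both identities in (3.1) lets us write $w_{k-1}$, $w_k$ and $w_{k+1}$ as integrals against one measure. Averaging the regularization under that measure gives a single level that separates both the consecutive volume ratios and the consecutive coefficient ratios.

**Proposition 3.2 (Effective regularization).** *For $1\le k<n$, define $\rho>0$ by $\rho^{-2}=\mathbb E[M_k^{-1}\Phi_k(M_k)]/w_k$. Then*
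$$
\frac{e_{k+1}}{e_k}\le\rho^2\le\frac{e_k}{e_{k-1}},\qquad
\frac{w_{k+1}}{w_k}\le\rho\le\frac{w_k}{w_{k-1}}.\tag{3.4}
$$

The proof is in Section SM3.

## 4. Main results

### 4.1. Touching principle

Put $\gamma_n=\sqrt{n/(n-1)}$ for $2\le n<\infty$, and $\gamma_\infty=1$.

**Theorem 4.1 (Touching principle).** *Let $\mathcal E$ and $\tilde{\mathcal E}$ have the same dimension $n\le\infty$, and let $1\le k<n$. Suppose that $c>0$ satisfies $c\,\tilde e_j\le e_j$ for all $j$, with equality at $j=k$. Then the numbers $d_m=1-\sqrt c\,\tilde V_m/V_m$ satisfy*
$$
d_{k-1}+d_{k+1}\ge2\gamma_n\,d_k\ge0.\tag{4.1}
$$

*Proof sketch.* The expectations in (3.1) make sense for any polynomial with positive coefficients, whether or not it comes from an ellipsoid. We pass from $P$ to $c\tilde P$ in two steps, first lowering the coefficients above $k$ and then those below $k$. Each step decreases $w_{k-1},w_k,w_{k+1}$ by integrals of explicit kernels against a common positive measure.

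The kernels of the first step involve only $\mathcal E$, and those of the second only $\tilde{\mathcal E}$. Newton's inequalities therefore apply to them, even though the intermediate polynomial may have nonreal roots. Both families of kernels satisfy a three-term inequality with the same $\rho$ from Proposition 3.2. See Section SM4. ∎

### 4.2. Uniqueness and stability

**Theorem 4.2 (Finite dimension).** *For any two ellipsoids of dimension $n<\infty$, let*
$$
\varepsilon=\max_{1\le k\le n}\Big|\log\frac{\tilde V_k}{V_k}\Big|,\qquad
\delta=\max_{1\le k\le n}\Big|\log\frac{\tilde e_k}{e_k}\Big|.
$$
*Then*
$$
2\varepsilon\le\delta\le8n\,\varepsilon.\tag{4.2}
$$
*In particular, if $\tilde V_k=V_k$ for $k=1,\dots,n$, then the ellipsoids are congruent.*

*Proof.* Each $w_k$ is nondecreasing and homogeneous of degree $1/2$ in the coefficients $e_0,\dots,e_n$ (Section SM1). This gives $2\varepsilon\le\delta$.

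For the other inequality, let $t=\max_{0\le j\le n}\log(\tilde e_j/e_j)$, attained at $j=k$. By symmetry it suffices to show that $t\le8n\varepsilon$. If $k=0$, then $t=0$. If $k=n$, then $t\le2\varepsilon$, because $V_n=\kappa_n\sqrt{e_n}$.

Otherwise, apply Theorem 4.1 with $c=\exp(-t)$. We have $d_{k\pm1}\le1-\sqrt c\exp(-\varepsilon)$ and $d_k\ge1-\sqrt c\exp(\varepsilon)$. Substituting these bounds in (4.1) and solving for $c$ gives
$$
\frac t2\le\log\frac{\gamma_n\exp(\varepsilon)-\exp(-\varepsilon)}{\gamma_n-1}.
$$
The right side vanishes at $\varepsilon=0$, and its derivative in $\varepsilon$ is
$$
\frac{\gamma_n\exp(2\varepsilon)+1}{\gamma_n\exp(2\varepsilon)-1}\le\frac{\gamma_n+1}{\gamma_n-1}=(\sqrt n+\sqrt{n-1})^2\le4n.
$$
Hence $t\le8n\varepsilon$. If $\varepsilon=0$, then $\tilde P=P$, so the roots $-1/a_i^2$ agree with multiplicity. ∎

### 4.3. Ellipsoids in Hilbert space

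In infinite dimension the maximum of $\tilde e_j/e_j$ need not be attained. A slight contraction of one ellipsoid fixes this.

**Theorem 4.3 (Infinite dimension).** *Two ellipsoids with square-summable semiaxes and with $\tilde V_k=V_k$ for all $k\ge1$ have the same semiaxes.*

*Proof.* The dimensions agree, so by Theorem 4.2 we may assume that both are infinite. Suppose that $\tilde e_j>e_j$ for some $j$, and choose $0<r<1$ with $r^j\tilde e_j>e_j$.

By (3.3), $\tilde e_m/e_m\le4(m+1)$, so $r^m\tilde e_m/e_m\to0$. This sequence equals $1$ at $m=0$ and exceeds $1$ at $m=j$. It therefore attains its maximum, say $1/c$, at some $k\ge1$.

Apply Theorem 4.1 to $\mathcal E$ and $\sqrt r\,\tilde{\mathcal E}$. Here $d_m=1-\sqrt c\,r^{m/2}$ is strictly concave in $m$, which contradicts (4.1). So $\tilde e_j\le e_j$ for all $j$, and by symmetry $\tilde P=P$. The zeros of this entire function are the numbers $-1/a_i^2$. ∎

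## 5. Properties and examples

### 5.1. Stability of the semiaxes

We pass from coefficients to roots by a standard argument of Ostrowski's type [11].

**Corollary 5.1 (Hölder stability).** *In the setting of Theorem 4.2, suppose that $\tau=\exp(8n\varepsilon)-1<1$. Then*
$$
\max_i|\log(\tilde a_i/a_i)|\le2n\operatorname{artanh}(\tau^{1/n}).
$$

*Proof.* By (4.2), $|\tilde e_j-e_j|\le\tau e_j$. Let $\eta=\operatorname{artanh}(\tau^{1/n})$, and suppose that $|x-\log a_i|>\eta$ for all $i$. On the circle $|z|=\exp(-2x)$,
$$
|P(z)|\ge P(|z|)\prod_i\tanh|x-\log a_i|>\tau P(|z|)\ge|\tilde P(z)-P(z)|.
$$
By Rouché's theorem, the two ellipsoids have equally many semiaxes larger than $\exp(x)$. These counts differ whenever $x$ lies strictly between $\log a_i$ and $\log\tilde a_i$. That interval is therefore contained in the excluded set of $x$, whose measure is at most $2n\eta$. ∎

**Remark 5.2 (The exponent $1/n$ is optimal).** Let $x_i$ and $\tilde x_i$ be the points where the Chebyshev polynomial of degree $n$ equals $0$ and $1/2$, respectively. Take $b_i=1+tx_i$ and $\tilde b_i=1+t\tilde x_i$ with $t\searrow0$. Then $\tilde e_j=e_j$ for $j<n$, and $|\tilde e_n-e_n|=(t/2)^n$. So $\varepsilon=O(t^n)$ by (4.2), while the semiaxes differ by order $t$.

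**Remark 5.3 (All $n$ volumes are needed).** By invariance of domain, no $n-1$ continuous functions separate the points of an open subset of $\mathbb R^n$.

### 5.2. An illustrative example

For the unit ball, $\mu_k=(n-k)/k$ and $\Phi_k(\mu_k)^2=n^n/(k^k(n-k)^{n-k})$. When $n=3$ and $k=1$, we have $w_1=4$, and (3.2) reads $\tfrac32\sqrt3\le4\le3\sqrt3$. If instead the last $n-k$ semiaxes tend to zero, then $w_k\to2a_1\cdots a_k$ and $\Phi_k(\mu_k)\to a_1\cdots a_k$. The constant 2 in (3.2) is therefore sharp.

## 6. Applications

### 6.1. Volumes of neighborhoods

By (1.1), $\operatorname{vol}(\mathcal E+rB^n)-\kappa_nr^n$ is a polynomial in $r$ of degree at most $n-1$. The volumes of any $n$ distinct parallel bodies of an ellipsoid thus determine $V_1,\dots,V_n$, and hence its semiaxes.

### 6.2. Anisotropy of Gaussian fields

Let $X_1,X_2,\dots$ be independent copies of a smooth, centered, stationary Gaussian field on $\mathbb R^n$ with unit variance and gradient covariance $\mathbf A\succ0$. By the Kac–Rice formula [1, 6], the set $\{X_1=\dots=X_k=0\}$ has mean $(n-k)$-dimensional measure
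$$
(2\pi)^{-k/2}\,\mathbb E\det(\mathbf S^\top\mathbf A\mathbf S)^{1/2}=k!\,(2\pi)^{-k}\,V_k(\mathcal E)
$$
per unit volume. These $n$ densities involve no directional measurement. By Theorem 4.2, they nevertheless determine every eigenvalue of $\mathbf A$.

## 7. Discussion and extensions

Once the regularization level is randomized, the equivalence between sketching and ridge regularization is precise enough to solve an inverse problem in fixed dimension. Several related questions remain open.

**Sharper constants.** We have not shown that the factor $n$ in (4.2) is necessary. Theorem 4.3 is also only qualitative.

**Future work.** We do not characterize the sequences that occur as intrinsic volumes of ellipsoids. It is also natural to replace the square root in (2.2) by another power, or by a logarithm. The logarithmic case asks whether the Lyapunov exponents of a product of real Gaussian matrices determine the spectrum of their covariance. Our method would need an analogue of Theorem 3.1 for that purpose.

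---

# Supplementary materials

Section SM1 extends $w_m$ to power series with positive coefficients. Sections SM2, SM3 and SM4 prove Theorem 3.1, Proposition 3.2 and Theorem 4.1.

## SM1. Useful facts

Fix $1\le n\le\infty$. Let $\mathcal P_n$ be the set of everywhere convergent series $P(s)=\sum_{j=0}^ne_js^j$ with all $e_j>0$. In this section $P$ need not come from an ellipsoid, and $e_0$ need not be $1$. For $s>0$, write $p_j=e_js^j$ and
$$
C_m=\sum_{l\le m}p_l,\qquad T_m=\sum_{j\ge m}p_j,\qquad L_m=\sum_{l<m}(m-l)p_l,\qquad U_m=\sum_{j>m}(j-m)p_j.
$$
Set $f_m=(P/s^m)^{1/2}$ and $F_m=T_m/P$. For $1\le m\le n$, the ratio $T_m/C_{m-1}$ increases from $0$ to $\infty$, so $F_m$ is a distribution function on $(0,\infty)$. Define
$$
w_m(P)=\int_0^\infty f_m\,dF_m\quad(1\le m\le n),\qquad w_0(P)=2\sqrt{e_0}.
$$
Section SM2 shows that this agrees with $w_m$ for ellipsoids. Clearly $w_m(cP)=\sqrt c\,w_m(P)$. For finite $n$ we have $f_n=(e_n/F_n)^{1/2}$, so $w_n(P)=2\sqrt{e_n}$.

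**Fact SM1.1.** *For $1\le m\le n$, we have $\inf f_m\le w_m(P)\le2\inf f_m$.*

*Proof.* The lower bound is immediate. For the upper bound, fix $s_*>0$, and put $f_*=f_m(s_*)$ and $F_*=F_m(s_*)$. The function $F_mf_m^2=T_m/s^m$ is nondecreasing, and $(1-F_m)f_m^2=C_{m-1}/s^m$ is nonincreasing. Using the first fact for $s\le s_*$ and the second for $s\ge s_*$,
$$
w_m(P)\le f_*\int_0^{F_*}\sqrt{\frac{F_*}x}\,dx+f_*\int_{F_*}^1\sqrt{\frac{1-F_*}{1-x}}\,dx=2f_*.\qquad∎
$$

Let $D=s\,d/ds$. For any smooth function $X$, the product rule gives
$$
f_m\,D(X/P)=2D\big(s^{-m/2}XP^{-1/2}\big)-s^{-m/2}P^{-1/2}(DX-mX).\tag{SM1.1}
$$

**Fact SM1.2.** *For $0\le m<n$, we have $w_m(P)=\int f_m\,dF_{m+1}$.*

*Proof.* For $m=0$, use $f_0=(e_0/(1-F_1))^{1/2}$. For $m\ge1$, take $X=p_m$ in (SM1.1). Then $X/P=F_m-F_{m+1}$ and $DX=mX$. The boundary term $e_ms^{m/2}P^{-1/2}$ vanishes at $0$. It also vanishes at $\infty$, because $P\ge e_{m+1}s^{m+1}$. Integrate against $ds/s$. ∎

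**Fact SM1.3.** *Let $P,Q\in\mathcal P_n$ with $Q\le P$ coefficientwise.*

*(i) If $1\le m\le n$ and the coefficients of index less than $m$ agree, then*
$$
w_m(P)-w_m(Q)=\int_0^\infty s^{-m/2}L_m\,\big(Q^{-1/2}-P^{-1/2}\big)\frac{ds}s.
$$

*(ii) If $0\le m<n$ and the coefficients of index greater than $m$ agree, then the same formula holds with $U_m$ in place of $L_m$.*

*Formula (i) also holds for $m=0$ if the constant terms agree, and (ii) holds for $m=n<\infty$ if the leading terms agree.*

*Proof.* In the last two cases both sides vanish.

For (i), take $X=-C_{m-1}$, which is the same for $P$ and $Q$. Then $X/P=F_m-1$ and $DX-mX=L_m$. Subtract (SM1.1) for $Q$ from (SM1.1) for $P$, and integrate against $ds/s$. The boundary term is
$$
2s^{-m/2}X\big(P^{-1/2}-Q^{-1/2}\big).
$$
At $0$ it is $O(s^{m/2})$, since $P-Q=O(s^m)$. At $\infty$ it is $O(1/s)$, since $X=O(s^{m-1})$ and both $P$ and $Q$ are at least a positive multiple of $s^m$.

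For (ii), use Fact SM1.2 and take $X=T_{m+1}$, so that $X/P=F_{m+1}$ and $DX-mX=U_m$. At $0$ the boundary term is $O(s^{m/2+1})$. Since $P,Q\ge X$, its absolute value is at most $s^{-m/2}(P-Q)X^{-1/2}$. At $\infty$ this is $O(s^{-1/2})$, because $P-Q=O(s^m)$ and $X\ge e_{m+1}s^{m+1}$. ∎

It follows that $Q\le P$ coefficientwise implies $w_m(Q)\le w_m(P)$ for every $m$. For $m=0$ this is clear. For $m\ge1$, lower the coefficients of index at least $m$ using (i), and then the others using (ii).

## SM2. Proof of Theorem 3.1

Now let $P(s)=\prod_i(1+sb_i)$. The count $N(1/s)$ is a sum of independent Bernoulli variables with means $sb_i/(1+sb_i)$, so it equals $j$ with probability $p_j/P$. Thus $F_k(s)=\mathbb P(N(1/s)\ge k)$ is the distribution function of $1/M_k$. Also $f_k(s)=\Phi_k(1/s)$.

The derivative of $\mathbb P(N\ge k)$ in the $i$th Bernoulli mean is the probability that the other variables sum to $k-1$. Therefore
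$$
F_k'(s)=\frac{s^{k-1}g_k(s)}{P(s)},\qquad g_k(s)=\sum_i\frac{b_i\,e^{(i)}_{k-1}}{1+sb_i}.\tag{SM2.1}
$$
For $n=\infty$ this follows by locally uniform convergence of the finite products. The first identity in (3.1) is thus equivalent to the formula of [3],
$$
V_k(\mathcal E)=\frac{\kappa_k}2\int_0^\infty s^{k/2-1}P(s)^{-1/2}g_k(s)\,ds.\tag{SM2.2}
$$

To prove (SM2.2), first let $n<\infty$. We have $h\nabla^2h=\mathbf A-\mathbf A\mathbf u\mathbf u^\top\mathbf A/h^2$. The matrix determinant lemma gives
$$
\det(\mathbf I+t\,h\nabla^2h)=P(t)\,\frac{\mathbf u^\top\mathbf A(\mathbf I+t\mathbf A)^{-1}\mathbf u}{h^2}.
$$
Comparing coefficients of $t^{k-1}$ shows that the integrand in (2.1) is
$$
\psi(\mathbf u)=h(\mathbf u)^{-k}\sum_ib_i\,e_{k-1}^{(i)}\,u_i^2.
$$
This function is homogeneous of degree $2-k$. For a standard normal vector $\mathbf z$, polar coordinates give $\mathbb E\psi(\mathbf z)=(2\pi)^{-k/2}\kappa_{n-k}^{-1}\int_{S^{n-1}}\psi$. Hence $V_k=(2\pi)^{k/2}\,\mathbb E\psi(\mathbf z)/k$. Now insert
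$$
h^{-k}=\frac{2^{-k/2}}{\Gamma(k/2)}\int_0^\infty s^{k/2-1}\exp(-sh^2/2)\,ds,\qquad
\mathbb E\big[z_i^2\exp(-sh(\mathbf z)^2/2)\big]=\frac{P(s)^{-1/2}}{1+sb_i}.
$$
Since $\pi^{k/2}/(k\Gamma(k/2))=\kappa_k/2$, we obtain (SM2.2).

For $n=\infty$, apply (SM2.2) to the first $N\ge k+1$ axes and let $N\to\infty$. The integrands are dominated by the integrable function $ke_k\,s^{k/2-1}\prod_{i\le k+1}(1+sb_i)^{-1/2}$.

So $w_k=w_k(P)$, and the second identity in (3.1) is Fact SM1.2. Next,
$$
2\mu\,\frac{d}{d\mu}\log\Phi_k(\mu)=k-\operatorname{tr}[\mathbf A(\mathbf A+\mu\mathbf I)^{-1}],
$$
and the right side increases in $\mu$. Hence $\mu_k$ minimizes $\Phi_k$, and (3.2) is Fact SM1.1.

It remains to prove (3.3), which is trivial for $k=0$ and for $k>n$. The lower bound follows from $f_k^2\ge e_k$. For the upper bound, the Cauchy–Binet formula gives $\mathbb E\det(\mathbf S^\top\mathbf A\mathbf S)=k!\,e_k$. By (2.2) and Jensen's inequality,
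$$
w_k^2\le\frac{4\cdot2^k\,\Gamma(k/2+1)^2}{k!}\,e_k=4(k+1)\,e_k\int_0^1\big(4x(1-x)\big)^{k/2}dx\le4(k+1)e_k.
$$
This bound passes to the limit $n=\infty$. ∎

## SM3. Proof of Proposition 3.2

Let $R=g_{k+1}/g_k$, so that $dF_{k+1}=sR\,dF_k$ by (SM2.1). The number $R(s)$ is an average of the ratios $r_i=e_k^{(i)}/e_{k-1}^{(i)}$, with weights proportional to $b_ie_{k-1}^{(i)}/(1+sb_i)$.

**Bounds on $R$.** We have $e_m=e_m^{(i)}+b_ie_{m-1}^{(i)}$. Log-concavity gives $e_{k+1}^{(i)}\le r_ie_k^{(i)}$ and $e_{k-1}^{(i)}\ge r_ie_{k-2}^{(i)}$. Hence $e_{k+1}\le r_ie_k$ and $e_k\ge r_ie_{k-1}$ for every $i$, and so
$$
\frac{e_{k+1}}{e_k}\le R(s)\le\frac{e_k}{e_{k-1}}.\tag{SM3.1}
$$

**Monotonicity of $R$.** Fix $i\ne j$, and let $t_m$ be the elementary symmetric functions with both $b_i$ and $b_j$ omitted. Then $r_i=\varphi(b_j)$ and $r_j=\varphi(b_i)$, where
$$
\varphi(x)=\frac{t_k+xt_{k-1}}{t_{k-1}+xt_{k-2}}.
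$$
This function is nondecreasing because $t_{k-1}^2\ge t_kt_{k-2}$. So $b_i\ge b_j$ implies $r_i\le r_j$.

The derivative $R'(s)$ is the covariance of $r_i$ and $-b_i/(1+sb_i)$ under the above weights. Both are nonincreasing in $b_i$, so $R'\ge0$. When $n=\infty$, termwise differentiation is justified by $\sum_ib_i<\infty$.

**Conclusion.** Let $\langle\cdot\rangle$ denote integration in $s$ against the probability measure $f_k\,dF_k/w_k$. By the definition of $w_m(P)$ and Fact SM1.2,
$$
\langle sR\rangle=1,\qquad\langle s^{1/2}\rangle=\frac{w_{k-1}}{w_k},\qquad\langle s^{1/2}R\rangle=\frac{w_{k+1}}{w_k}.
$$
The first identity and (SM3.1) show that $\langle s\rangle=\rho^{-2}$ is finite. They also show that $\rho^2=\langle sR\rangle/\langle s\rangle$ satisfies the first pair of bounds in (3.4).

Jensen's inequality gives $w_{k-1}/w_k\le\langle s\rangle^{1/2}=1/\rho$. Since $R$ is nondecreasing, Chebyshev's association inequality gives $\langle s\rangle\langle R\rangle\le\langle sR\rangle=1$, that is, $\langle R\rangle\le\rho^2$. By the Cauchy–Schwarz inequality,
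$$
\frac{w_{k+1}}{w_k}\le\langle sR\rangle^{1/2}\langle R\rangle^{1/2}\le\rho.\qquad∎
$$

## SM4. Proof of Theorem 4.1

We begin with the three-term inequalities for the kernels of Fact SM1.3.

**Lemma SM4.1.** *Let $P$ be a positive multiple of $\det(\mathbf I+s\mathbf A)$, let $1\le k<n$, and let $\rho>0$. Put $\ell_m=s^{-m/2}L_m$ and $u_m=s^{-m/2}U_m$. For every $s>0$:*

*(i) if $\rho^2\le e_k/e_{k-1}$, then $\rho^{-1}\ell_{k+1}+\rho\,\ell_{k-1}\ge2\gamma_n\ell_k$;*

*(ii) if $\rho^2\ge e_{k+1}/e_k$, then $\rho^{-1}u_{k+1}+\rho\,u_{k-1}\ge2\gamma_nu_k$.*

*Proof.* Let $y=\rho\sqrt s$.

For (i), the first inequality in (2.3) gives $y^2p_{l-1}\le(l/k)p_l$ for $1\le l\le k$. Therefore
$$
C_k-y^2C_{k-1}=p_0+\sum_{l=1}^k(p_l-y^2p_{l-1})\ge L_k/k.
$$
Since $L_{k+1}=L_k+C_k$ and $L_{k-1}=L_k-C_{k-1}$,
$$
\frac{L_{k+1}+y^2L_{k-1}}y\ge\frac{1+1/k+y^2}{y}\,L_k\ge2\sqrt{1+1/k}\;L_k\ge2\gamma_nL_k.
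$$
Multiplying by $s^{-k/2}$ gives (i).

For (ii), the second inequality in (2.3) gives
$$
y^2T_k-T_{k+1}=\sum_{j\ge k}(y^2p_j-p_{j+1})\ge\frac{y^2U_k}{n-k}.
$$
Since $U_{k+1}=U_k-T_{k+1}$ and $U_{k-1}=U_k+T_k$,
$$
\frac{U_{k+1}+y^2U_{k-1}}y\ge\frac{1+y^2\big(1+\frac1{n-k}\big)}y\,U_k\ge2\sqrt{1+\tfrac1{n-k}}\;U_k\ge2\gamma_nU_k.
$$
Multiplying by $s^{-k/2}$ gives (ii). ∎

*Proof of Theorem 4.1.* Let $Q=c\tilde P$ have coefficients $q_j$, so that $q_j\le e_j$ and $q_k=e_k$. Define
$$
H(s)=\sum_{j\le k}e_js^j+\sum_{j>k}q_js^j.
$$
Then $H\in\mathcal P_n$ and $Q\le H\le P$ coefficientwise. The series $H$ agrees with $P$ at indices at most $k$, and with $Q$ at indices at least $k$.

For $m\in\{k-1,k,k+1\}$, apply Fact SM1.3(i) to $(P,H)$ and Fact SM1.3(ii) to $(H,Q)$. This gives
$$
d_mw_m=w_m(P)-w_m(Q)=\int_0^\infty\ell_m\,\big(H^{-1/2}-P^{-1/2}\big)\frac{ds}s+\int_0^\infty u_m\,\big(Q^{-1/2}-H^{-1/2}\big)\frac{ds}s,
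$$
where $\ell_m$ is formed from $P$ and $u_m$ from $Q$. The two differences in parentheses are nonnegative and do not depend on $m$. In particular, $d_m\ge0$.

Let $\rho$ be the number given by Proposition 3.2 for $\mathcal E$. Then
$$
\frac{q_{k+1}}{q_k}\le\frac{e_{k+1}}{e_k}\le\rho^2\le\frac{e_k}{e_{k-1}}.
$$
So Lemma SM4.1(i) applies to $P$, and Lemma SM4.1(ii) applies to $Q$, with the same $\rho$. Integrating the two inequalities and adding them,
$$
\rho^{-1}w_{k+1}\,d_{k+1}+\rho\,w_{k-1}\,d_{k-1}\ge2\gamma_n\,w_k\,d_k.
$$
By (3.4), both $\rho^{-1}w_{k+1}$ and $\rho\,w_{k-1}$ are at most $w_k$. Since $d_{k\pm1}\ge0$, dividing by $w_k$ gives (4.1). ∎
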